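# ENDOSCOPIC CHARACTER IDENTITIES FOR THETA LIFTS AND STABLE TRANSFER FACTORS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that, over a $p$-adic field, the Euler–Poincaré theta lift from $Mp(2n)$ to $SO(2m+1)$ commutes with endoscopic transfer for all $m$ and $n$, and we compute it in terms of Langlands parameters. Its stable part is an explicit singular integral operator. This yields Langlands' stable transfer factors for three families of classical groups of arbitrary rank, extending the Gelfand–Graev formula for $SL(2)$. It also exhibits the symplectic root numbers as the eigenvalues of one explicit kernel.

## 1. INTRODUCTION

Gan and Savin [GS12] defined the local Langlands correspondence for the $p$-adic group $Mp(2n)$ by theta lifting to the forms of $SO(2n+1)$. C. Luo [Luo18] showed that the resulting packets satisfy the character identities of the endoscopy theory of Adams, Renard and W.W. Li [Ada98, Ren99, Li11]. Thus, in equal rank, theta lifting and endoscopic transfer are compatible up to a root number. Luo's proof compares global trace formulas, and it raises two questions:

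- Does theta lifting commute with endoscopic transfer in arbitrary ranks, and is there a local reason for this?
- Which operator does theta lifting induce on stable characters?

The second is a case of Langlands' problem of stable transfer [Lan13], which asks for the kernel of a functorial lift of stable characters. The model is the Gelfand–Graev formula for $SL(2)$ [GGP69]. Apart from formal cases such as parabolic induction, the $p$-adic kernels known to us have as source a torus or a group of semisimple rank one (see for instance [Lan13, Joh17]). In this paper we answer both questions.

Let $F$ be a $p$-adic field and $\psi$ a non-trivial character of $F$. Let $W$ be symplectic of dimension $2n$, and $\widetilde{Sp}(W)$ the eightfold metaplectic cover. Let $V$ be quadratic of dimension $2m+1$ and discriminant $1$, and let $\omega$ be the Weil representation of $SO(V)\times\widetilde{Sp}(W)$. For a genuine representation $\sigma$ of finite length put
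$$\Theta_i(\sigma)=H_i(Sp(W),\omega\otimes\sigma^\vee),\qquad \vartheta_V(\sigma)=\sum_i(-1)^i\Theta_i(\sigma).$$
Here $\Theta_0$ is the big theta lift, and $\vartheta_V$ is the Euler–Poincaré lift introduced by Adams, Prasad and Savin [APS17].

A tempered parameter $\phi:WD_F\to Sp_{2n}(\mathbb C)$, with component group $A_\phi$, gives a packet $\{\tilde\pi_\eta:\eta\in\hat A_\phi\}$ of $\widetilde{Sp}(W)$ and a stable character $S_\phi$ of the split $SO(2n+1)$. A *stable virtual character* will mean a linear combination of characters parabolically induced from such $S_\phi$ and from representations of general linear groups. Let $\nu_k$ and $\nu_k^A$ be the $k$-dimensional irreducible representations of the Deligne and the Arthur $SL_2$. For $d\ge0$ let $S_\phi[d]$ be the stable character of the Arthur parameter $\phi\oplus\nu^A_{2d}$. For $e>0$ put
$$S_\phi[-e]=\begin{cases}2(-1)^{a}S_{\phi-\nu_{2e}}&\text{if }\nu_{2e}\text{ has odd multiplicity in }\phi,\\0&\text{otherwise,}\end{cases}$$
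where $a$ is the number of $k$ with $1\le k<e$ such that $\nu_{2k}$ has even multiplicity in $\phi$.

For $n'+n''=n$, let $Trans^W$ be the endoscopic transfer from $SO(2n'+1)\times SO(2n''+1)$ to $\widetilde{Sp}(W)$. Let $Trans^V$ be the transfer from $SO(2(m-n')+1)\times SO(2n'+1)$ to $SO(V)$, understood as $0$ if $n'>m$.

**Main Theorem.** *For all $a,b\ge 0$ there is a linear map $\mathcal K$ from the stable virtual characters of $SO(2a+1)$ to those of $SO(2b+1)$, with the following properties.*

(i) *For all $V$, $W$ and all stable virtual characters $S'$, $S''$,*
$$\vartheta_V\big(Trans^W(S'\otimes S'')\big)=Trans^V(\mathcal KS''\otimes S').$$

(ii) *For tempered $\phi$ one has $\mathcal KS_\phi=\epsilon(1/2,\phi,\psi)\,S_\phi[b-a]$.*

(iii) *Let $\phi$ be tempered, and let $s$ centralize $\phi$ with $s^2=1$. Let $\phi'$ and $\phi''$ be the $+1$ and $-1$ eigenspaces of $s$. Then for every $m$,*
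$$\sum_{\eta\in\hat A_\phi}\eta(s)\,\vartheta_V(\tilde\pi_\eta)=Trans^V\big(S_{\phi''}[m-n]\otimes S_{\phi'}\big).$$

Since $\vartheta_V$ commutes with parabolic induction, (iii) determines it on the whole Grothendieck group.

We now describe the kernel of $\mathcal K$. We record a regular stable class with eigenvalues $y_i^{\pm1}$ by the polynomial $\gamma(T)=\prod_i(y_i+y_i^{-1}-T)$. Let $\Sigma(G)$ be the set of these polynomials for a group $G$, with the measure coming from the maximal tori. We regard a stable character, multiplied by the square root $|D|^{1/2}$ of the Weyl discriminant, as a function on $\Sigma(G)$.

An irreducible factor of $\gamma$ with root $t$ is *split* if $t^2-4$ is a square in $F(t)$, and *elliptic* otherwise. Write $\gamma=\gamma_s\gamma_e$ accordingly, and let $r(\gamma)$ be the number of elliptic factors. Let $\gamma^-$ be obtained from $\gamma$ by negating the roots. Define
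$$[A,B]=\prod_t\,(t^2-4,\,B(t))_{F(t)},$$
a product of Hilbert symbols with one root $t$ for each irreducible factor of $A$. Consider the following pairs of quasi-split groups, where $\delta$ is a discriminant and $\chi_\delta=(\delta,\cdot)$.

| Case | $H$ | $G$ | $\gamma^\sharp$ | $e(x,\gamma)$ | $S^G_\phi$ |
|---|---|---|---|---|---|
| B ($\delta=1$) | $SO(2n+1)$ | $SO(2m+1)$ | $\gamma^-$ | $[x,\gamma^-\cdot\gamma^-(2)]$ | $\epsilon(1/2,\phi,\psi)S_\phi[m-n]$ |
| C | $Sp(2n)$ | $SO(2n+2,\delta)$ | $\gamma$ | $[x,\gamma]$ | $S_{\phi\chi_\delta\oplus1}$ |
| D ($\delta\neq1$) | $SO(2n,\delta)$ | $Sp(2n)$ | $\gamma$ | $[\gamma,x]$ | $S_{(\phi\oplus1)\chi_\delta}$ |

In Case D, $S_\phi$ means the sum of the characters in the packet of $O(2n,\delta)$, restricted to $SO(2n,\delta)$. For $\alpha\in C_c^\infty(\Sigma(G))$ put
$$\mathcal K^*\alpha(\gamma)=2^{r(\gamma)}\,(\delta,\gamma_s(2))\ \mathrm{pf}\!\int e(x,\gamma_e)\,\frac{|D(x)D(\gamma_e)|^{1/2}}{|Res(x,\gamma_e^\sharp)|}\;\alpha(x\gamma_s^\sharp)\,dx. \tag{1}$$
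Here $x$ has degree $\mathrm{rank}\,G-\deg\gamma_s$, and the integral is $0$ if this number is negative. The discriminants $D(x)$ and $D(\gamma_e)$ are taken in groups of the types of $G$ and $H$, and $Res$ is the resultant. The symbol pf means that $|Res|^{-1}$ is replaced by $|Res|^{z-1}$ and $z\to0^+$.

**Stable Transfer Theorem.** *In each of the three cases, for every tempered parameter $\phi$ of $H$ and every $\alpha\in C_c^\infty(\Sigma(G))$,*
$$\int_{\Sigma(G)}S^G_\phi(x)\,\alpha(x)\,dx=\int_{\Sigma(H)}S_\phi(\gamma)\,\mathcal K^*\alpha(\gamma)\,d\gamma .$$

Case D with $n=1$ is the Gelfand–Graev formula. Case B with $m=n$ says that each $S_\phi$ is an eigenfunction of the kernel (1), with eigenvalue $\epsilon(1/2,\phi,\psi)$. This is the local origin of the root number in Luo's identity.

We indicate what is borrowed. For $m\ge n$, part (iii) says that the lifts of a tempered packet fill out an Arthur packet. For small theta lifts, this belongs to the known results on Adams' conjecture [Ada89, Mœg11b, AG17a, Che26]. Our contributions are the commutation (i), the range $m<n$ in which higher homology contributes, and the kernel (1). The statements about parameters use [Art13] and Luo's theorem. The identity of orbital integrals behind (i) is proved locally.

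Our tool is a trace formula for $\vartheta$. It has the shape of the Cauchy–Harish-Chandra integral of Przebinda [Prz00], which Loke and Przebinda carried over to $p$-adic groups and conjectured to give the character of $\Theta_0$ [LP22, LP23]. We include a proof of the version that we need. It adapts the Euler–Poincaré functions of [Kot88, SS97] and the systems of idempotents of [MS10].

The paper is organized as follows. Section 2 collects the inputs from the Langlands correspondence and the basic properties of $\Theta_i$. Section 3 recalls the transfer factors and proves the trace formula. Section 4 computes the character of $\omega$, including its singular terms. Section 5 shows that these terms are exactly the endoscopic ones, which proves (i). Section 6 identifies $\mathcal K$.

## NOTATIONS AND FACTS

- $F$ is a finite extension of $\mathbb Q_p$, with $p=2$ allowed. Its ring of integers is $\mathcal O$, and $\varpi$ is a uniformizer. Over a finite extension we use $\psi\circ tr$ and the normalized absolute value. We write $\epsilon(\phi)=\epsilon(1/2,\phi,\psi)=\pm1$ for symplectic $\phi$. One has $\epsilon(\nu_{2k})=-1$.
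- $V$ carries a symmetric bilinear form of discriminant $\delta=(-1)^{\lfloor\dim V/2\rfloor}\det V$. If $\dim V$ is odd, we assume $\delta=1$ and put $G(V)=SO(V)$, $G(W)=\widetilde{Sp}(W)$; the split space is denoted by $V^+$. If $\dim V$ is even, we put $G(V)=O(V)$, $G(W)=Sp(W)$.
- $\omega$ is normalized so that $O(V)$ acts linearly in the Schrödinger models, and so that $V=\langle1\rangle$ gives the Weil representation $\omega_\psi$. The character of $\omega_\psi$ is $\Xi$. The element $-1\in\widetilde{Sp}(W)$ acts by $\pm1$ on the even and odd parts of $\omega_\psi$.
- On the cover, test functions and representations have opposite central types, and integrals are taken over the linear group.
- In $G=G(U)$, the stabilizer $P$ of an isotropic $k$-plane has Levi factor $L=GL_k\times G_k$, with $G_k=G(U_k)$. On the cover, $GL_k$ is split by the Schrödinger model. We write $\tau\rtimes\pi$ for normalized induction and $r_k$ for the normalized Jacquet functor. The coefficient of $|\cdot|^z$ in the semisimplification of $r_1\pi$ is $Jac_z\pi$.
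- An element is *regular* if its characteristic polynomial is separable. A regular element is *anisotropic* if it preserves no non-zero isotropic subspace, or equivalently if its centralizer is compact.
- $\Gamma(G)$ is the set of $G$-classes of regular elements in the identity component. It carries the measure given locally by Haar measures on the maximal tori. These are chosen compatibly with products and isomorphisms, with mass one on compact tori. We put $J_f(g)=|D(g)|^{1/2}\int_{T_g\backslash G}f(u^{-1}gu)\,du$, and let $I_\pi$ be $|D|^{1/2}$ times the character of $\pi$.

We use the following standard facts, for $G$ and its Levi subgroups.

- **(F1)** Characters of finite length representations are locally integrable, and $tr\,\pi(f)=\int_{\Gamma(G)}I_\pi J_f$ if $f$ or the character is supported on the identity component. If $tr\,\pi(f)=0$ for all irreducible $\pi$, then $J_f=0$. Submodules of finitely generated smooth modules are finitely generated. See [Clo87, Kaz86, Li12, BD84].
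- **(F2)** The constant term $f_P$ satisfies $J_{f_P}=J_f$ on the regular elements of $L$, and $tr(\tau\rtimes\pi)(f)=tr(\tau\otimes\pi)(f_P)$.
- **(F3)** If $l\in L$ is regular and contracts the unipotent radical of $P$, then $I_\pi(l)=I_{r_k\pi}(l)$ [Cas77]. The proof uses only Iwahori factorizations and Jacquet's lemma, so it covers $O(V)$ and $\widetilde{Sp}(W)$.

## 2. LOCAL LANGLANDS CORRESPONDENCE AND THETA LIFTS

### 2.1. Packets

Let $\phi,s,\phi',\phi''$ be as in the Main Theorem. We use four known results.

**(L1)** [GS12, Luo18] In equal rank, the small theta lift of $\tilde\pi_\eta$ to $SO(V^+)$ is non-zero exactly when $\eta(-1)=1$. These lifts $\pi_\eta$ sum to $S_\phi$. Moreover,
$$Trans^W(S_{\phi'}\otimes S_{\phi''})=\epsilon(\phi'')\sum_\eta\eta(s)\tilde\pi_\eta .$$

**(L2)** For $d\ge1$ there are semisimple representations $\pi_\eta[d]$ of the split $SO(2n+2d+1)$ such that
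$$Trans^{V^+}(S_{\phi''}[d]\otimes S_{\phi'})=\sum_{\eta\in\hat A_\phi}\eta(s)\,\pi_\eta[d].$$
This is [Art13, Theorem 2.2.1] for $\phi\oplus\nu_{2d}^A$ and the element $(-s,1)$. Indeed, the component group modulo the centre is $A_\phi$, and the product of $(-s,1)$ with Arthur's element $(1,-1)$ maps to $s$.

By [Art13, Proposition 7.4.1], $\pi_1[d]$ contains the unique irreducible subrepresentation of
$$|\cdot|^{1/2-d}\times\cdots\times|\cdot|^{-1/2}\rtimes\pi_1. \tag{2}$$
If $\phi$ is discrete, then $\pi_1[d]$ is irreducible. This follows from Mœglin's parametrization [Mœg11a], [Xu17b, §8], because the parameter is multiplicity-free and each of its summands is trivial on one of the two copies of $SL_2$.

**(L3)** [Xu17a, §7] Let $\phi$ be discrete and $e\ge0$. Then $Jac_{e+1/2}S_\phi=S_{\phi-\nu_{2e+2}+\nu_{2e}}$ if $\nu_{2e+2}\subset\phi$, and it is $0$ otherwise.

**(L4)** [GI14, Appendix C], [AG17b] In Case C, the non-zero big theta lifts of the members of the packet of $\phi$ restrict irreducibly to $G$. They list the packet of $\phi\chi_\delta\oplus1$ without repetition. In Case D there are two spaces $V$, with the same isometry group. The non-zero big theta lifts of the members of the packets of these two groups $O(V)$ are irreducible. They list the packet of $(\phi\oplus1)\chi_\delta$ without repetition.

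### 2.2. Homological theta lifts

Until the end of Section 3, $\{U,U'\}=\{V,W\}$ and we lift from $H=G(U')$ to $G=G(U)$. If $\dim V$ is odd we take $U=V$. Put
$$\mathcal T(\sigma)=\sum_i(-1)^iH_i(H,\omega\otimes\sigma),\qquad\text{so that}\qquad\vartheta(\sigma)=\mathcal T(\sigma^\vee).$$
If $\sigma$ has finite length, so do these homology groups (cf. [APS17]). A proof that does not use the present subsection follows Proposition 3.2.4.

Kudla's filtration [Kud86], [GI14, Appendix C] of $r_k\omega$ has graded pieces
$$J^a=Ind\big(\chi_{k,a}\otimes C_c^\infty(GL_a)\otimes\omega_{U_k,U'_a}\big),\qquad 0\le a\le k.$$
The induction is from parabolic subgroups of $GL_k$ and $H$ with Levi factors $GL_{k-a}\times GL_a$ and $GL_a\times H_a$, and $J^a=0$ if the second does not exist. Here $\chi_{k,a}$ is a character of $GL_{k-a}$, and $(b,b')\in GL_a\times GL_a$ acts by $\varphi(u)\mapsto\chi_\delta(\det b)\varphi(b'^{-1}ub)$. The piece $J^0$ is the quotient given by evaluation at $0$ in the mixed model. One has
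$$\chi_{1,0}=|\cdot|^{1+(\dim W-\dim V)/2}\quad(U=V),\qquad \chi_{1,0}=\chi_\delta|\cdot|^{(\dim V-\dim W)/2}\quad(U=W).$$
The same description holds with $G$ and $H$ interchanged.

**Lemma 2.2.1** (cf. [APS17]). (i) *For $\tau$ on $GL_k$ one has $\mathcal T(\tau\rtimes\sigma_0)=\tau\chi_\delta\rtimes\mathcal T(\sigma_0)$. The right side is $0$ if $U_k$ does not exist.*

(ii) *One has $r_k\mathcal T(\sigma)=\sum_a\sum(\chi_{k,a}\times\tau\chi_\delta)\otimes\mathcal T(\sigma_0)$. The inner sum is over the constituents $\tau\otimes\sigma_0$ of $r_a\sigma$, and $\sigma_0$ is lifted to $G_k$.*

*Proof.* For a parabolic subgroup $Q$ of $H$ with Levi factor $M$, Shapiro's lemma gives $H_i(H,Ind_Q\Pi_1\otimes\Pi_2)=H_i(M,\Pi_1\otimes r_Q\Pi_2)$. Also $C_c^\infty(GL_a)$ is projective, and $(C_c^\infty(GL_a)\otimes\tau)_{GL_a}=\tau\chi_\delta$. Since $r_k$ is exact, Kudla's filtration gives (ii).

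For (i), take $\Pi_2=\omega$ and filter $r_Q\omega$. The piece $a=k$ gives the right side. Each term coming from a piece with $a<k$ has as a factor the Euler characteristic of $GL_{k-a}$ with coefficients of finite length. This vanishes because the centre is not compact. $\square$

**Lemma 2.2.2.** *Let $\sigma$ be irreducible and tempered. Assume $\dim V>\dim W$ if $U=V$, and $\dim W\ge\dim V$ if $U=W$. Then $\Theta_i(\sigma)=0$ for $i>0$. If $U=V^+$, then $\Theta_0(\sigma)$ is irreducible or zero, and $\Theta_0(\tilde\pi_1)$ is the irreducible subrepresentation of (2), with $d=m-n$.*

*Proof.* Let $\hat U$ be the sum of $U$ and a hyperbolic plane, and let $\chi$ be the character $\chi_{1,0}$ for $\hat U$. By assumption $\chi$ has negative exponent. Consider the long exact homology sequence of $0\to J^1\to r_1\omega\to J^0\to0$, tensored with $\sigma^\vee$. The exponents of $GL_1$ on the terms coming from $J^1$ occur in $r_1\sigma^\vee$, so they are non-negative. Hence the generalized $\chi$-eigenspace of $r_1\Theta_i^{\hat U}(\sigma)$ is $\chi\otimes\Theta_i^U(\sigma)$.

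Far enough up the Witt tower, $\Theta_i(\sigma)$ vanishes for $i>0$ and $\Theta_0(\sigma)$ is irreducible, by Chen and Zou [CZ23, §§5–6]. The vanishing now descends.

Let $U=V^+$ and $\chi=|\cdot|^z$. Kudla's filtration for $U$ shows that $Jac_z\Theta_0^U(\sigma)=0$. So $\Theta_0^U(\sigma)$ is zero or is the highest $\chi$-derivative of $\Theta_0^{\hat U}(\sigma)$. As $\chi\neq\chi^{-1}$, the highest derivative of an irreducible representation is irreducible [AM23, §3]. Thus irreducibility descends as well. The last assertion follows from Frobenius reciprocity. $\square$

## 3. ENDOSCOPY THEORY AND TRACE FORMULA

### 3.1. Endoscopy

**Regular classes.** Let $R_g$ be the polynomial of a regular element $g$. To an irreducible factor with root $t_i$ attach
$$F_i=F(t_i),\qquad E_i=F_i[y]/(y^2-t_iy+1),\qquad sgn_i=(t_i^2-4,\cdot)_{F_i}.$$
The torus of $g$ is $\prod E_i^1$. For a polynomial $R$, the value $|D(R)|$ is $|disc\,R|$ times $|R(2)|$, $|R(2)R(-2)|$ or $1$, in types B, C and D respectively. For $u\in F^\times$ one has $[R,u]=(R(2)R(-2),u)$.

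A regular $g\in SO(V)$ decomposes $V$ as $\bigoplus E_i$, with forms $tr_{E_i/F}(c_iu\bar v)$ for some $c_i\in F_i^\times$. If $\dim V$ is odd, there is also a fixed line $\langle a\rangle$, and $a=R_g(2)R_g(-2)$ modulo squares. A regular $h\in Sp(W)$ decomposes $W$ into symplectic planes over the fields $F_j$, on which it acts by elements $h_j\in SL_2(F_j)$.

Over a polynomial $R$ there are $2^{r(R)}$ classes in $Sp(W)$, obtained by changing the elliptic $h_j$ within their stable classes. There are also $2^{r(R)}$ orthogonal classes, spread over the spaces of given dimension and discriminant. They are obtained by changing the signs $sgn_i(c_i)$. See [Li11, Wal10].

**Transfer factors.** Let $\lambda(h)$ be the phase of $\Xi(-\tilde h)/\Xi(\tilde h)$. It is multiplicative over orthogonal sums. If $R_h=\gamma'\cdot\gamma''^-$, and $h'$ is the part of $h$ belonging to $\gamma'$, then Li's factor ([Li11], [Luo18, §3.1.2]) reads
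$$\Delta(\gamma',\gamma'';\tilde h)=\frac{\Xi(\tilde h)}{|\Xi(\tilde h)|}\,\lambda(h')\,[\gamma''^-,\ \gamma'\cdot\gamma'(-2)].$$
Now let $\dim V$ be odd and $R_g=x\gamma'$. In the variable $t=y+y^{-1}$, Waldspurger's formula [Wal10, §1.10] for the Langlands–Shelstad factor of the pure inner form $SO(V)$, without $\Delta_{IV}$, reads
$$\Delta^V(x,\gamma';g)=[\gamma',\ -2c\,\dot R_g\cdot R_g(-2)].$$
Here the dot is the derivative, and $c$ takes the value $c_i$ at $t_i$. The normalized characters of $Trans^W(S'\otimes S'')$ and $Trans^V(S\otimes S')$ are
$$\sum\Delta(\gamma',\gamma'';\tilde h)S'(\gamma')S''(\gamma'')\qquad\text{and}\qquad\sum\Delta^V(x,\gamma';g)S(x)S'(\gamma'),$$
summed over the factorizations of $R_h$ and $R_g$ with the prescribed degrees. Replacing $\tilde h$ by its inverse conjugates $\Delta$.

**Lemma 3.1.1.** *Let $A,B$ be coprime separable polynomials that do not vanish at $\pm2$. Then*
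$$[A,\ B\cdot B(2)]=[B,\ A\cdot A(-2)].$$

*Proof.* Apply the reciprocity law on $\mathbb P^1$ [BT73] to $\{T^2-4,A,B\}\in K_3^M(F(T))/2$, and evaluate with the Hilbert symbol, which is compatible with norms. The place $\infty$ contributes nothing, because $T^2-4$ is a square there. We get
$$[A,B]\,[B,A]=(A(2),B(2))\,(A(-2),B(-2)).$$
The right side equals $[A,B(2)]\,[B,A(-2)]$. $\square$

If $A$ is split, then $[A,\cdot]=1$. The lemma therefore shows that $\Delta$ and $\Delta^V$ do not change when the split factors of all the polynomials are deleted.

### 3.2. A local trace formula

**Truncated traces.** Identify $V\otimes W$ with $\mathbb W=Hom(U,U')$, on which $(g,h)$ acts by $w\mapsto hwg^{-1}$. Let $w^*w$ be the pull-back to $U$ of the form of $U'$. It represents the linear form $X\mapsto\langle Xw,w\rangle$ on $Lie\,G$, and it vanishes exactly when $w$ has isotropic image. Fix norms on all these spaces.

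The Heisenberg group acts on the space $\mathcal S$ of $\omega$ by operators satisfying $\rho(w)\rho(w')=\psi(\frac12\langle w,w'\rangle)\rho(w+w')$. Call a lattice $A\subset\mathbb W$ *small* if $\psi(\frac12\langle A,A\rangle)=1$. Then the average $e_A$ of $\rho$ over $A$ is a projector of finite rank, with image $\mathcal S^A$. We have the eigenspace decomposition
$$\mathcal S=\bigoplus_{w\in\mathbb W/A^\perp}\mathcal S_w,\qquad\mathcal S_w=\rho(w)\mathcal S^A .$$
Fix a small $A$. For a compact open subgroup $K\subset G$, let $e_K$ be the projector onto $\mathcal S^K$.

**Lemma 3.2.1.** *There is a constant $C$ such that $e_K\mathcal S_w\ne0$ implies $\|w^*w\|\le C(1+\|w\|)$.*

*Proof.* After shrinking $K$, we may assume that it fixes $\mathcal S^A$ pointwise. Let $c>0$ be small, $\|X\|\le c/(1+\|w\|)$, and $k=\exp X$. Then $k\in K$ and $kw-w\in A$. So $k$ acts on $\mathcal S_w$ by the scalar $\psi(\frac12\langle kw,w\rangle)=\psi(\frac12\langle Xw,w\rangle)$. This scalar must be $1$ for all such $X$, which gives the bound. $\square$

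**Lemma 3.2.2.** *For large $N$, the $H$-module $\mathcal S^K$ is generated by $e_K\mathcal S^{\varpi^NA}$.*

*Proof.* If $w^*w=0$, some $h\in H$ contracts the image of $w$, so that $hw\in\varpi A^\perp$. By compactness there are $\varepsilon>0$ and a finite set of elements $h$ that suffices for all $w\in A^\perp$ with $\|w^*w\|\le\varepsilon$.

Let $N$ be large, $w\in\varpi^{-N}A^\perp$ and $e_K\mathcal S_w\neq0$. By Lemma 3.2.1, the previous paragraph applies to $\varpi^Nw$. So $hw\in\varpi^{1-N}A^\perp$ for some $h$ in our finite set. As $hA\supset\varpi^{N-1}A$, we get $\omega(h)\mathcal S_w\subset\mathcal S^{\varpi^{N-1}A}$. Thus $e_K\mathcal S^{\varpi^NA}$ lies in the $H$-module generated by $e_K\mathcal S^{\varpi^{N-1}A}$. $\square$

Both lemmas also hold with $G$ and $H$ interchanged.

**Lemma 3.2.3.** (i) *If $(g,h)$ has no eigenvalue $1$ on $\mathbb W$, then $tr(\omega(g,h)e_B)$ is independent of the lattice $B$ once $B$ lies in a sufficiently small lattice. This holds locally uniformly, and the value is that of the Weil character.*

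(ii) *If $h\in H$ is anisotropic and $f\in C_c^\infty(G)$, then $tr(\omega(f)\omega(h)e_B)$ is likewise eventually constant. Its value $\mathcal C_h(f)$ is an invariant distribution in $f$.*

*Proof.* For $B\subset A$, the trace is the sum over $w\in B^\perp/A^\perp$ of the traces of the diagonal blocks on the spaces $\mathcal S_w$. We show that only finitely many blocks are non-zero. If the block of $\omega(g,h)$ at $w$ is non-zero, then $hwg^{-1}-w$ lies in $(A\cap hAg^{-1})^\perp$, which is bounded. In case (i) this bounds $w$.

In case (ii), a non-zero block requires this condition for some $g\in supp\,f$. It also requires $e_K\mathcal S_w\ne0$, where $f$ is $K$-invariant. Suppose that such $w$ were unbounded. Rescaling and passing to a limit, Lemma 3.2.1 would give $w\neq0$ with $w^*w=0$ and $hw=wg$. The image of $w$ would be a non-zero $h$-stable isotropic subspace, which is impossible. Finally, conjugating $f$ only changes $B$, so $\mathcal C_h$ is invariant. $\square$

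Let $\Omega$ be an open subset of a torus or of a Levi subgroup, such that conjugation $G\times\Omega\to G$ is submersive. Then invariant generalized functions restrict to $\Omega$. For any lattice $B$, the functions $tr(\omega(g,h)e_{\varpi^NB})$ are invariant under conjugation by a fixed open subgroup. Hence, as a weak limit on $\Omega$,
$$\mathcal C_h|_\Omega=\lim_N\ tr(\omega(\cdot,h)e_{\varpi^NB}). \tag{3}$$
We may take $B$ adapted to an orthogonal decomposition of $\mathbb W$ that is stable under $\Omega$ and $h$. The traces in (3) then factor.

**A resolution.** Let $\mathcal X$ be the simplicial complex of chains of lattices $\Lambda\subset U'$ with $\varpi\Lambda^\#\subset\Lambda\subset\Lambda^\#$, where $\Lambda^\#$ is the dual lattice. It is locally finite, and $H$ acts with compact open stabilizers. There are finitely many orbits, because the Gram matrices of such lattices form a compact set with open congruence classes.

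We identify $\mathcal X$ with the set of self-dual additive norms in the building of $GL(U')$ [BrT84]. A norm $x$ corresponds to the chain of lattices $\{x\ge r\}$, $-\frac12<r\le0$. The barycentric coordinate of a lattice is twice the length of the interval on which it occurs. As the fixed set of an isometric involution, $\mathcal X$ is a convex subset of a CAT(0) space, and its closed simplices are convex. Let $\Lambda_x=\{x>-\frac12\}$ be the largest lattice of the chain.

Let $\Lambda^0\subset U$ be a lattice so large that all the lattices $Hom(\Lambda^0,\varpi^{-1}\Lambda_x)$ are small. Let $e_x$ be the projector attached to $Hom(\Lambda^0,\Lambda_x)$. It depends only on the open simplex $\mathsf s$ containing $x$, and we also write it as $e_{\mathsf s}$. These projectors have two properties.

- **(P1)** The $e_{\mathsf t}$ with $\mathsf t\ge\mathsf s$ commute, and $e_{\mathsf t}e_{\mathsf s}=e_{\mathsf t}$. This holds because $\Lambda_{\mathsf s}\subset\Lambda_{\mathsf t}\subset\varpi^{-1}\Lambda_{\mathsf s}$.
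- **(P2)** If $z$ lies on the geodesic $[x,y]$, then $e_xe_ze_y=e_xe_y$. Indeed, a basis splitting both $x$ and $y$ shows that $\Lambda_z=(\Lambda_z\cap\Lambda_x)+(\Lambda_z\cap\Lambda_y)$. So $e_z=e'e''$ with $e_xe'=e_x$ and $e''e_y=e_y$.

Let $C_j=\bigoplus_{\mathsf s_0<\dots<\mathsf s_j}e_{\mathsf s_j}\mathcal S$, with the simplicial differential of the barycentric subdivision.

**Proposition 3.2.4.** *$C_\bullet$ is a resolution of $\sum_xe_x\mathcal S$.*

*Proof.* Let $\ell$ be the squared distance to a base point of $\mathcal X$. It is strictly convex along geodesics, so it has a unique minimum $p(\mathsf s)$ on each closed simplex. Enumerate the simplices so that $\ell(p(\mathsf s))$ does not decrease, and so that simplices with the same $p(\mathsf s)$ are consecutive and ordered by dimension. Let $C^i$ be the subcomplex of chains formed from the first $i$ simplices. We show by induction that $C^i$ has homology only in degree $0$, and that this homology injects into $\mathcal S$. Let $\mathsf s$ be the $i$-th simplex and $p=p(\mathsf s)$.

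Suppose that $p$ is interior to a proper face $\mathsf s'$. The earlier faces of $\mathsf s$ are those containing $\mathsf s'$, and they form a poset with a least element. The quotient $C^i/C^{i-1}$ is the tensor product of the augmented chain complex of this poset with another complex. So it is acyclic.

Suppose that $p$ is interior to $\mathsf s$. Then no face is earlier, and the earlier cofaces form the set $\mathcal L=\{\mathsf t>\mathsf s:\ell(p(\mathsf t))<\ell(p)\}$. Decompose $e_{\mathsf s}\mathcal S$ into joint eigenspaces $\mathcal S_\chi$ of the $e_{\mathsf t}$, $\mathsf t\ge\mathsf s$. Let $\mathcal L_\chi$ consist of the $\mathsf t\in\mathcal L$ with $e_{\mathsf t}=1$ on $\mathcal S_\chi$. Then $C^i/C^{i-1}$ is the sum over $\chi$ of $\mathcal S_\chi$ tensored with the augmented chain complex of $\mathcal L_\chi$, with the augmentation in degree $0$.

Take a ball about $p$ inside the open star of $\mathsf s$. Let $Z$ be the set of its points $x$ with $\ell(x)<\ell(p)$ and $e_x=1$ on $\mathcal S_\chi$. By (P2), $Z$ is convex. It is covered by the non-empty, relatively closed, convex sets $Z\cap\bar{\mathsf t}$ with $\mathsf t\in\mathcal L_\chi$, and this family is closed under non-empty intersections. By the nerve theorem, $\mathcal L_\chi$ is empty or acyclic. So the homology of $C^i/C^{i-1}$ is $q\mathcal S$ in degree $0$, where
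$$q=e_{\mathsf s}\prod_{\mathsf t\in\mathcal L}(1-e_{\mathsf t}).$$

For injectivity it remains to see that $qe_{\mathsf u}=0$ for each earlier simplex $\mathsf u$. Put $y=p(\mathsf u)$. Then $y\ne p$, $\ell(y)\le\ell(p)$ and $e_{\mathsf u}=e_ye_{\mathsf u}$. A point $z\ne p$ of $[p,y]$ close to $p$ has $\ell(z)<\ell(p)$, so it is interior to some $\mathsf t\in\mathcal L$. By (P2), $qe_y=qe_pe_ze_y=qe_{\mathsf t}e_y=0$. $\square$

Suppose that $K$ stabilizes $\Lambda^0$, and replace $\Lambda^0$ by $\varpi^{-N}\Lambda^0$ with $N$ large. By Lemma 3.2.2, $C_\bullet^K$ is then a finite projective resolution of the $H$-module $\mathcal S^K$. So $H_i(H,\omega\otimes\sigma)^K$ is the homology of a complex with finite-dimensional terms
$$\bigoplus_c\ (e_c\mathcal S^K\otimes\sigma)^{H_c}. \tag{4}$$
Here $c$ runs over the $H$-orbits of chains of simplices, $H_c$ is the stabilizer, and $e_c$ is the projector of the largest simplex of $c$.

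In particular $H_i(H,\omega\otimes\sigma)$ is admissible. Resolving $\sigma$ by finitely generated projectives shows that it is also a subquotient of a finite sum of modules $\mathcal S^{K'}$, with $K'\subset H$ compact open. By Lemma 3.2.2 and (F1) it is finitely generated, and hence it has finite length.

**Theorem 3.2.5.** *For each $f\in C_c^\infty(G)$ there is a test function $f^H$ on $H$ such that*
$$tr\,\mathcal T(\sigma)(f)=tr\,\sigma(f^H)\qquad\text{for all }\sigma\text{ of finite length.}$$
*Let $h=(b,h_0)\in GL_k\times H_k$ represent a class in $\Gamma(H)$, with $h_0$ anisotropic. Write $f_P=\sum f_1\otimes f_0$ on $GL_k\times G_k$. Then*
$$J_{f^H}(h)=\chi_\delta(\det b)\,|D(h_0)|^{1/2}\sum J_{f_1}(b)\,\mathcal C_{h_0}(f_0). \tag{5}$$
*The right side is $0$ if $U_k$ does not exist.*

*Proof.* By (F1), the trace identity determines $J_{f^H}$. Let $G^{(j)}$ be the open and closed set of elements with exactly $j$ eigenvalues of absolute value $<1$. Define $H^{(j)}$ in the same way. In Steps 1 and 2 we construct $f^H$ and prove (5) for anisotropic $h$.

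*Step 1: $f$ is supported in $G^{(0)}$.* By a partition of unity, we may assume that $f$ is supported in the stabilizer of a lattice $\Lambda^0$. This stabilizer acts on (4), if $K$ is chosen normal in it. Taking alternating traces gives the trace identity with
$$f^H(h)=\sum_c(-1)^{\dim c}\,\frac{1_{H_c}(h)}{vol(H_c)}\,tr(\omega(f)\omega(h)e_c).$$
This function is supported in $H^{(0)}$. For anisotropic $h$, its unnormalized orbital integral is $\sum(-1)^{\dim c}\,tr(\omega(f)\omega(h)e_c)$, summed over all chains $c$ fixed by $h$. These chains triangulate $\mathcal X^h$. This set is convex, and it is non-empty and compact because the centralizer of $h$ is compact. We are free to enlarge $N$, so we may assume that each of these finitely many traces equals $\mathcal C_h(f)$. As $\mathcal X^h$ has Euler characteristic $1$, (5) follows.

*Step 2: $f$ is supported in $G^{(j)}$ with $j>0$.* Let $P$ have Levi factor $GL_j\times G_j$. Let $L^+$ be the set of $(b,g_0)$ with $g_0\in G_j^{(0)}$ and all eigenvalues of $b$ of absolute value $<1$. Conjugation $G\times L^+\to G^{(j)}$ is a surjective submersion whose fibres are orbits of the Levi factor. For an invariant generalized function $\Phi$, its integration formula reads
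$$\Phi(f)=(\delta_P^{-1/2}\Phi|_{L^+})(f_P^+),\qquad f_P^+=1_{L^+}f_P. \tag{6}$$
By (F3), this gives $tr\,\pi(f)=tr\,r_j\pi(f_P^+)$. Conversely, every test function on $L^+$ has the same traces as some such $f_P^+$. The same statements hold on $H$.

Write $f_P^+=\sum f_1\otimes f_0$, and evaluate Lemma 2.2.1(ii) on it, using Step 1 for each $f_0$. The term of index $a$ has the form $tr\,r_a\sigma(\varphi_a)$, where $\varphi_a$ is supported in the analogue of $L^+$ in $GL_a\times H_a$. So this term is the trace of $\sigma$ on a function supported in $H^{(a)}$. Let $f^H$ be the sum of these functions. Only $a=0$ contributes at an anisotropic $h$, and it contributes $(\chi_{j,0}\otimes\mathcal C_h)(f_P^+)$.

We compare this with $\mathcal C_h(f)$. In the mixed model, $\omega=\omega_1\otimes\omega_{U_j,U'}$. The pair $(b,h)$ acts in $\omega_1$ by $\varphi(u)\mapsto(\delta_P^{1/2}\chi_{j,0})(b)\,\varphi(h^{-1}ub)$. The map $\beta:u\mapsto h^{-1}ub$ is contracting, so $|\det(1-\beta)|=1$. Therefore the character of $\omega_1$ at $(b,h)$ is $(\delta_P^{1/2}\chi_{j,0})(b)$. By (3) and (6), $\mathcal C_h(f)=(\chi_{j,0}\otimes\mathcal C_h)(f_P^+)$, as required.

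*Step 3: general $h$.* By Lemma 2.2.1(i) and (F2), the constant term of $f^H$ on $GL_k\times H_k$ has the same traces as $\sum(\chi_\delta\circ\det)f_1\otimes f_0^{H_k}$. Now (F1), (F2) and the anisotropic case give (5). $\square$

## 4. THE CHARACTER OF THE WEIL REPRESENTATION ON A DUAL PAIR

In this section $g$ is orthogonal and $h$ is symplectic, whichever way we lift. We fix one of them, which is anisotropic, and let the other vary in the regular part of its torus. We write $K(g,h)$ for the resulting restriction of $\mathcal C$. Where $(g,h)$ has no eigenvalue $1$, the same symbol denotes the Weil character.

### 4.1. Rank one

Let $k/F$ be finite, and let $E/k$ be a quadratic étale algebra with quadratic character $sgn$. Give $E$ the form $(u,v)=c\,tr_{E/k}(u\bar v)$. Let $g\in E^1$ have trace $t$, and let $h\in SL_2(k)$ have trace $t'\ne\pm2$.

**Lemma 4.1.1.** (i) *If $t\neq t'$, then $K(g,h)=sgn(t'-t)/|t'-t|$.*

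(ii) *Let $E$ be a field. Near a point where $t=t'$,*
$$K(g,h)=\mathrm{pf}\,\frac{sgn(t'-t)}{|t'-t|}+\frac{sgn(2c)\,\overline{\lambda(h)}}{2\,|t^2-4|^{1/2}}\ \mathrm{Dir},$$
*where $\mathrm{Dir}$ is the Dirac mass at that point, relative to the probability measure on $E^1$. Moreover $\lambda(h)^2=sgn(-1)$, and $\lambda$ takes opposite values on the two classes in the stable class of $h$.*

*Proof.* Let $q(u)=cN(u)$, and write $\gamma_\psi$ for the Weil index. After conjugation, $h$ has diagonal entries $a_1,a_2$ and lower left entry $b\neq0$. By the standard formulas [JL70, §1], $\omega(h)$ acts on $C_c^\infty(E)$ by the kernel
$$\mu\,|b|^{-1}\psi\Big(\frac{a_1q(u)-(u,v)+a_2q(v)}{b}\Big),\qquad\mu=\gamma_\psi(q)^{-1}sgn(b).$$
In Lemma 3.2.3, choose $B$ so that $e_B$ cuts off to a large lattice in $E$ and averages over a much smaller one. The trace then becomes the integral along the diagonal. Since $(u,gu)=t\,q(u)$, we obtain
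$$K(g,h)=\mu\,|b|^{-1}\,\hat\nu\Big(\frac{t'-t}{b}\Big),\qquad\hat\nu(z)=\int_E\psi(zq(u))\,du .$$
For $z\ne0$ one has $\hat\nu(z)=\gamma_\psi(q)sgn(z)/|z|$. This proves (i).

Let $E$ be a field. The image of the self-dual measure $du$ under $q$ is $C(1+sgn(cr))\,dr$, where $C>0$ does not depend on $c$. Taking Fourier transforms gives
$$\hat\nu=C\,\mathrm{Dir}_0+\gamma_\psi(q)\,\mathrm{pf}\,sgn(z)/|z| .$$
For $c=1$, in the coordinates $N=N(u)$ and $t=tr\,u$, one has $du=|t^2-4N|^{-1/2}dN\,dt$. So the probability measure on $E^1$ is locally $(2C)^{-1}|t^2-4|^{-1/2}dt$. Thus the Dirac term of $K$ is $\frac12\mu\,|t^2-4|^{-1/2}\,\mathrm{Dir}$.

Apply the same diagonal integral to $\omega_\psi$. Up to a common factor, the phase of $\Xi(\pm\tilde h)$ is the Weil index of $\frac{t'\mp2}{2b}u^2$. So $\lambda(h)$ is the Weil index of $\frac{t'+2}{2b}u^2-\frac{t'-2}{2b}v^2$, which is equivalent to $\frac{t'+2}{2b}N$. Since $t'+2$ is a norm,
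$$\lambda(h)=\gamma_\psi(N)\,sgn(2b).$$
Hence $\mu=sgn(2c)\overline{\lambda(h)}$. The last assertions follow because $\gamma_\psi(N)^2=sgn(-1)$, and because $sgn(b)$ separates the two classes. $\square$

### 4.2. General rank

**Proposition 4.2.1.** *Near a given point,*
$$K(g,h)=\kappa\sum_J\ \prod_{j\in J}\frac{sgn_j(-2c_j\dot R_h(t_j))\,\overline{\lambda(h_j)}}{2\,|\dot R_h(t_j)|\,|t_j^2-4|^{1/2}}\,\mathrm{Dir}_j\ \cdot\ \mathrm{pf}\prod_{i\notin J}\frac{sgn_i(R_h(t_i))}{|R_h(t_i)|}. \tag{7}$$
*Here $i$ indexes the irreducible factors of $R_g$, and $J$ runs over the subsets of the factors common to $R_g$ and $R_h$ at that point. Absolute values are taken in $F_i$. One has $\kappa=1$ if $\dim V$ is even, and $\kappa=[R_g,R_h(2)]\,\Xi(\tilde h)$ if $\dim V$ is odd.*

*Proof.* Let $\dim V$ be even. Write $t'_j$ and $F'_j$ for the roots and fields attached to $h$. Then $V\otimes W$ is an orthogonal sum of spaces as in Section 4.1, one for each field factor $k$ of each algebra $F_i\otimes F_j'$. On $\prod E_i^1\times\prod SL_2(F'_j)$, the representation $\omega$ is the tensor product of their Weil representations. Indeed, the groups $E_i^1$ act linearly in both models, and the groups $SL_2(F'_j)$ are perfect.

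We apply (3). A factor $k$ is singular only if $t_i=t'_j$ in $k$. In that case $F_i=k=F'_j$, and $E_i$ is a field. Because $g$ and $h$ are regular, the singular factors involve distinct indices $i$ and distinct indices $j$. So they are generalized functions of separate variables. The other factors stabilize locally uniformly.

Now use Lemma 4.1.1. For fixed $i$, the product of all the expressions $sgn(t_j'-t_i)/|t_j'-t_i|$ is $sgn_i(R_h(t_i))/|R_h(t_i)|$. If the singular factor is left out, $R_h(t_i)$ is replaced by $-\dot R_h(t_i)$ on the singular locus. This gives (7).

If $\dim V$ is odd, the fixed line $\langle a\rangle$ contributes the character $\Xi_a$ of its Weil representation. The product $\Xi_a\overline\Xi$ is the character attached to the plane $\langle a,-1\rangle$ and the identity element. By Lemma 4.1.1(i) with $t=2$, it equals $(a,R_h(2))/|R_h(2)|$. As $|\Xi|^2=|R_h(2)|^{-1}$, we get $\Xi_a=[R_g,R_h(2)]\,\Xi$. $\square$

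## 5. TRANSFER OF ORBITAL INTEGRALS

Let $\dim V=2m+1$, $G=SO(V)$ and $H=\widetilde{Sp}(W)$. In this section $\mathcal K^*$ is the operator (1) of Case B. For $f\in C_c^\infty(G)$ with regular support put
$$f^{\mathcal E}(x,\gamma')=\sum_{g:\ R_g=x\gamma'}\Delta^V(x,\gamma';g)\,J_f(g).$$

**Theorem 5.0.1.** *If $\gamma'\gamma''^-$ is separable, then*
$$\sum_{h:\ R_h=\gamma'\gamma''^-}\overline{\Delta(\gamma',\gamma'';\tilde h)}\ J_{f^H}(\tilde h)=\mathcal K^*\big(f^{\mathcal E}(\cdot,\gamma')\big)(\gamma''). \tag{8}$$
*The right side is $0$ if $\deg\gamma'>m$.*

*Proof.* For $\tilde h=(b,\tilde h_0)$ with $h_0$ anisotropic, (5) and (F2) give
$$J_{f^H}(\tilde h)=\int_{\Gamma(G_k)}|D(g_0)D(h_0)|^{1/2}\,K(g_0,\tilde h_0)\,J_f(b,g_0)\,dg_0. \tag{9}$$
The transfer factors do not see split factors, by Lemma 3.1.1. The split factors enter (1) and (9) in the same way. So we may assume that $\gamma'$ and $\gamma''$ have only elliptic factors.

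Put $A=\gamma'$ and $B=\gamma''^-$, and insert (7) into the left side of (8). Each term belongs to a set $J$ of irreducible factors of $R_h=AB$. Within the stable class of $h$, this term varies only through
$$\prod_{j\in J}\overline{\lambda(h_j)}\cdot\prod_{j\mid A}\overline{\lambda(h_j)} .$$
By Lemma 4.1.1, the sum over the $2^{r(AB)}$ classes vanishes unless $J$ is the set of factors of $A$.

The remaining term is supported on the classes with $R_g=Ax$, and the Dirac masses turn $dg$ into $dx$. Its numerical coefficient is $2^{r(AB)}2^{-r(A)}=2^{r(\gamma'')}$. Its absolute value is
$$\frac{|D(g)D(h)|^{1/2}}{|R_h(2)|^{1/2}\,|disc\,A\cdot Res(A,B)|\,|A(2)A(-2)|^{1/2}\,|Res(x,AB)|}=\frac{|D(x)D(\gamma'')|^{1/2}}{|Res(x,B)|}.$$
Here we used $|disc(AB)|=|disc\,A\cdot disc\,B|\,|Res(A,B)|^2$, the same formula for $Ax$, and $|B(-2)|=|\gamma''(2)|$.

It remains to compute the phase. The phases of $\Xi(\tilde h)$ cancel, and $\overline{\lambda(h')}^{\,2}=[A,-1]$. So the phase is
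$$[A,-1]\ [B,A\cdot A(-2)]\ [Ax,A(2)B(2)]\ [A,-2c\dot AB]\ [x,AB].$$
We regroup it as
$$[A,2c\dot A\cdot A(2)]\cdot\Big([A,B\cdot B(2)]\,[B,A\cdot A(-2)]\Big)\cdot[x,A\cdot A(2)]\cdot[x,B\cdot B(2)].$$
By Lemma 3.1.1, the bracket is $1$ and $[x,A\cdot A(2)]=[A,x\cdot x(-2)]$. At the roots of $A$ one has $\dot Ax=\dot R_g$. Also $[A,A(2)A(-2)]=[A,-1]$, because $(u,u)=(u,-1)$. Therefore the phase equals
$$[A,-2c\dot R_g\cdot R_g(-2)]\cdot[x,B\cdot B(2)]=\Delta^V(x,\gamma';g)\ e(x,\gamma'').$$
This proves (8). $\square$

*Proof of part (i) of the Main Theorem.* The transfer of a stable virtual character to $\widetilde{Sp}(W)$ is a virtual character, by (L1) and parabolic descent. Using the datum with $n'=0$, define
$$\mathcal KS=\vartheta_{V^+}\big(Trans^W(1\otimes S)\big).$$
The contragredient of $Trans^W(S'\otimes S'')$ has normalized character $\sum\overline\Delta\,S'S''$. So Theorem 3.2.5, (F1) and (8) give
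$$tr\,\vartheta_V\big(Trans^W(S'\otimes S'')\big)(f)=\iint S'(\gamma')\,S''(\gamma'')\ \mathcal K^*\big(f^{\mathcal E}(\cdot,\gamma')\big)(\gamma'')\ d\gamma''\,d\gamma'. \tag{10}$$
The integral converges absolutely, by the Weyl integration formula.

Take $n'=0$ and $V=V^+$. Then $f^{\mathcal E}$ is the stable orbital integral of $f$, and it can be any $\alpha\in C_c^\infty(\Sigma(G))$. So the character of $\mathcal KS$ is stable, and in all ranks
$$\int\mathcal KS\cdot\alpha=\int S\cdot\mathcal K^*\alpha. \tag{11}$$
Apply (11) to the inner integral in (10). This gives (i) on the regular set, hence everywhere.

Finally, Lemma 2.2.1(i) and the descent of $\Delta$ give
$$\mathcal K(\tau\rtimes S)=\omega_\tau(-1)\ \tau\rtimes\mathcal KS, \tag{12}$$
where $\omega_\tau$ is the central character of the irreducible representation $\tau$. Together with part (ii), this shows that $\mathcal K$ preserves stable virtual characters as defined in the introduction. $\square$

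## 6. TRANSFER OF STABLE CHARACTERS

By (L1) and part (i),
$$\sum_\eta\eta(s)\,\vartheta_V(\tilde\pi_\eta)=Trans^V\big(\epsilon(\phi'')\,\mathcal KS_{\phi''}\otimes S_{\phi'}\big). \tag{13}$$
So part (iii) follows from part (ii). By (11), so does Case B of the Stable Transfer Theorem. We prove (ii) for $\mathcal K$ from rank $n$ to rank $m$, with $V=V^+$.

### 6.1. Case $m=n$

By Lemma 2.2.2 and (L1), $\vartheta_V(\tilde\pi_\eta)$ is $\pi_\eta$ if $\eta(-1)=1$, and it is $0$ otherwise. Taking $s=-1$ in (13) gives $\mathcal KS_\phi=\epsilon(\phi)S_\phi$.

### 6.2. Case $m>n$

Fix $d=m-n$ and argue by induction on $n$. For $n=0$ both sides are the trivial character. For $n>0$ put
$$E_\phi=\epsilon(\phi)\,\mathcal KS_\phi-S_\phi[d],\qquad Y_\eta=\vartheta_V(\tilde\pi_\eta)-\pi_\eta[d].$$
Subtract (L2) from (13). By the induction hypothesis,
$$\sum_\eta\eta(s)\,Y_\eta=\begin{cases}0&\text{if }s\ne-1,\\E_\phi&\text{if }s=-1.\end{cases}$$

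If $\phi$ is not discrete, its centralizer contains a non-trivial torus. So the connected component of $-1$ contains an element $s\neq-1$ with $s^2=1$. The left side depends only on the component of $s$, and therefore $E_\phi=0$.

If $\phi$ is discrete, its centralizer is $A_\phi$. Summing over $s$ gives $E_\phi=|A_\phi|\,Y_1$. By Lemma 2.2.2 and (L2), both $\vartheta_V(\tilde\pi_1)$ and $\pi_1[d]$ are the irreducible subrepresentation of (2). So $E_\phi=0$.

### 6.3. Case $m<n$

Write $\mathcal K_e$ for the operator $\mathcal K$ that lowers the rank by $e$. Let $S^\flat$ be the contragredient of $Trans^W(1\otimes S)$, so that $\mathcal KS=\mathcal T(S^\flat)$.

Apply (F3) to $S^\flat$ and to $S$, at elements whose $GL_1$-components are $b$ and $-b$ with $|b|$ small. The descent of $\Delta$ and the linear independence of the characters of $F^\times$ give $Jac_z(S^\flat)=(Jac_zS)^\flat$. When the rank is lowered by $e$, one has $\chi_{1,0}=|\cdot|^{e+1/2}$. So Lemma 2.2.1(ii) with $k=1$ yields
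$$\mathcal K_{e+1}=Jac_{e+1/2}\circ\mathcal K_e-\mathcal K_e\circ Jac_{e+1/2}. \tag{14}$$

We prove $\mathcal K_eS_\phi=\epsilon(\phi)S_\phi[-e]$ for all tempered $\phi$ by induction on $e$. The case $e=0$ is Section 6.1. Since $\epsilon(\tau\oplus\tau^\vee)=\omega_\tau(-1)$, formula (12) reduces each step to discrete $\phi$.

If $\nu_{2e+2}\not\subset\phi$, both terms of (14) vanish on $S_\phi$, by (L3). Suppose that $\nu_{2e+2}\subset\phi$, and put $\phi_0=\phi-\nu_{2e+2}$. If $e=0$, then (14) gives
$$\mathcal K_1S_\phi=(\epsilon(\phi)-\epsilon(\phi_0))\,S_{\phi_0}=2\epsilon(\phi)\,S_{\phi_0}.$$
Let $e>0$, and let $a$ count the $k$ with $1\le k<e$ and $\nu_{2k}\not\subset\phi$. There are two cases.

- If $\nu_{2e}\subset\phi$, the first term of (14) is $2(-1)^a\epsilon(\phi)S_{\phi_0}$. The second vanishes, because $\nu_{2e}$ occurs twice in $\phi_0+\nu_{2e}$.
- If $\nu_{2e}\not\subset\phi$, the first term vanishes. The second contributes $-2(-1)^a\epsilon(\phi)S_{\phi_0}$, because $\epsilon(\phi_0+\nu_{2e})=\epsilon(\phi)$.

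In both cases the result is $\epsilon(\phi)S_\phi[-e-1]$. This completes the proof of the Main Theorem. $\square$

*Remark.* The signs for $m<n$ come from higher homology. Take $n=1$, $m=0$ and $\phi=\nu_2$. Then (iii) gives $\vartheta_V=1$ on the odd Weil representation, and $\vartheta_V=-1$ on the other member of the packet. The latter has no theta lift, but it has a non-split extension with the even Weil representation.

### 6.4. Even orthogonal groups

It remains to prove Cases C and D of the Stable Transfer Theorem. Let $\sigma$ be the sum of the members of the packet of $\phi$. In Case C this is a representation of $Sp(W)$. In Case D we take it on $O(V)$ for each of the two spaces $V$; its character is supported on $SO(V)$, because the packet is stable under twisting by $\det$. In both cases $\sigma^\vee$ has normalized character $S_\phi$. By Lemma 2.2.2 and (L4), $\vartheta(\sigma)$ has character $S^G_\phi$ on $G$, after summing over $V$ in Case D.

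Choose $f$ with regular support in $G$ whose orbital integrals, summed over the classes with a given polynomial, equal $\alpha$. By Theorem 3.2.5 and (F1),
$$\int S_\phi^G\cdot\alpha=\int S_\phi(\gamma)\sum J_{f^H}\ d\gamma ,$$
where the inner sum is over the $2^{r(\gamma)}$ classes with polynomial $\gamma$.

Insert (5) and (7). Each Dirac factor changes sign with $\lambda(h_j)$ in Case C, and with $sgn_j(c_j)$ in Case D. So all terms with $J\neq\emptyset$ cancel in the sum. The term $J=\emptyset$ is $\mathrm{pf}\,[R_g,R_h]/|Res(R_g,R_h)|$, with $g$ orthogonal and $h$ symplectic, and it depends only on the two polynomials. Finally, $\det b=\gamma_s(2)$ modulo squares, because $y+y^{-1}-2=(y-1)^2/y$. Hence the inner sum is $\mathcal K^*\alpha(\gamma)$. $\square$

## REFERENCES

[Ada89] J. Adams, *L-functoriality for dual pairs*, Astérisque 171–172 (1989).

[Ada98] J. Adams, *Lifting of characters on orthogonal and metaplectic groups*, Duke Math. J. 92 (1998).

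[AG17a] H. Atobe and W. T. Gan, *Local theta correspondence of tempered representations and Langlands parameters*, Invent. Math. 210 (2017).

[AG17b] H. Atobe and W. T. Gan, *On the local Langlands correspondence and Arthur conjecture for even orthogonal groups*, Represent. Theory 21 (2017).

[AM23] H. Atobe and A. Mínguez, *The explicit Zelevinsky–Aubert duality*, Compos. Math. 159 (2023).

[APS17] J. Adams, D. Prasad and G. Savin, *Euler–Poincaré characteristic for the oscillator representation*, Progr. Math. 323 (2017).

[Art13] J. Arthur, *The endoscopic classification of representations: orthogonal and symplectic groups*, AMS Colloq. Publ. 61, 2013.

[BD84] J. Bernstein and P. Deligne, *Le « centre » de Bernstein*, in Représentations des groupes réductifs sur un corps local, Hermann, 1984.

[BrT84] F. Bruhat and J. Tits, *Schémas en groupes et immeubles des groupes classiques sur un corps local*, Bull. Soc. Math. France 112 (1984).

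[BT73] H. Bass and J. Tate, *The Milnor ring of a global field*, Lecture Notes in Math. 342, 1973.

[Cas77] W. Casselman, *Characters and Jacquet modules*, Math. Ann. 230 (1977).

[Che26] J. Chen, *Construction of local Arthur packets for metaplectic groups and the Adams conjecture*, arXiv:2603.11602.

[Clo87] L. Clozel, *Characters of non-connected, reductive p-adic groups*, Canad. J. Math. 39 (1987).

[CZ23] R. Chen and J. Zou, *Big theta equals small theta generically*, arXiv:2309.06343.

[GGP69] I. M. Gelfand, M. I. Graev and I. I. Piatetski-Shapiro, *Representation theory and automorphic functions*, Saunders, 1969.

[GI14] W. T. Gan and A. Ichino, *Formal degrees and local theta correspondence*, Invent. Math. 195 (2014).

[GS12] W. T. Gan and G. Savin, *Representations of metaplectic groups I*, Compos. Math. 148 (2012).

[JL70] H. Jacquet and R. P. Langlands, *Automorphic forms on GL(2)*, Lecture Notes in Math. 114, 1970.

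[Joh17] D. Johnstone, *A Gelfand–Graev formula and stable transfer factors for $SL_n(F)$*, Ph.D. thesis, University of Chicago, 2017.

[Kaz86] D. Kazhdan, *Cuspidal geometry of p-adic groups*, J. Analyse Math. 47 (1986).

[Kot88] R. Kottwitz, *Tamagawa numbers*, Ann. of Math. 127 (1988).

[Kud86] S. Kudla, *On the local theta-correspondence*, Invent. Math. 83 (1986).

[Lan13] R. P. Langlands, *Singularités et transfert*, Ann. Math. Québec 37 (2013).

[Li11] W.-W. Li, *Transfert d'intégrales orbitales pour le groupe métaplectique*, Compos. Math. 147 (2011).

[Li12] W.-W. Li, *La formule des traces pour les revêtements de groupes réductifs connexes II*, Ann. Sci. Éc. Norm. Supér. 45 (2012).

[LP22] H. Y. Loke and T. Przebinda, *The character correspondence in the stable range over a p-adic field*, arXiv:2207.07298.

[LP23] H. Y. Loke and T. Przebinda, *A Cauchy–Harish-Chandra integral for a dual pair over a p-adic field, the definition and a conjecture*, arXiv:2303.02192.

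[Luo18] C. Luo, *Endoscopic character identities for metaplectic groups*, arXiv preprint, 2018.

[Mœg11a] C. Mœglin, *Multiplicité 1 dans les paquets d'Arthur aux places p-adiques*, Clay Math. Proc. 13, 2011.

[Mœg11b] C. Mœglin, *Conjecture d'Adams pour la correspondance de Howe et filtration de Kudla*, in Arithmetic geometry and automorphic forms, 2011.

[MS10] R. Meyer and M. Solleveld, *Resolutions for representations of reductive p-adic groups via their buildings*, J. reine angew. Math. 647 (2010).

[Prz00] T. Przebinda, *A Cauchy Harish-Chandra integral, for a real reductive dual pair*, Invent. Math. 141 (2000).

[Ren99] D. Renard, *Endoscopy for $Mp(2n,\mathbb R)$*, Amer. J. Math. 121 (1999).

[SS97] P. Schneider and U. Stuhler, *Representation theory and sheaves on the Bruhat–Tits building*, Publ. Math. IHÉS 85 (1997).

[Wal10] J.-L. Waldspurger, *Les facteurs de transfert pour les groupes classiques: un formulaire*, Manuscripta Math. 133 (2010).

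[Xu17a] B. Xu, *On the cuspidal support of discrete series for p-adic quasisplit Sp(N) and SO(N)*, Manuscripta Math. 154 (2017).

[Xu17b] B. Xu, *On Mœglin's parametrization of Arthur packets for p-adic quasisplit Sp(N) and SO(N)*, Canad. J. Math. 69 (2017).
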